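\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ind}{\Pi_{\mathsf{Ind}}}
\newcommand{\Seq}{\Pi_{\mathsf{Seq}}}
\newcommand{\BB}{\Pi_{\mathsf{BB}}}

\title{Sharp Bounds for Learning Distributions under Communication Constraints via Fisher Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each of $n$ nodes holds one sample from a parametric distribution and may send $k$ bits about it. Barnes, Han and \"Ozg\"ur bounded the minimax squared error from below under two tail conditions on the score function. We replace their bound by an equality. For every regular identifiable model with a compact parameter set, we determine the limit of $n$ times the minimax risk under independent, sequential and blackboard protocols. We also characterize the largest Fisher information in $k$ bits, within a universal factor, by the tails of the score. For the Gaussian location model with $2^k\le d+1$ we find the limit in closed form. To do so we prove Tarpey's conjecture that a regular simplex is an optimal quantizer of the standard Gaussian, previously known for at most three points. For diagonal Gaussian covariance estimation, where the optimal rate was open, we determine the risk up to universal constants for all values of the parameters. In this model interaction can reduce the risk by a factor of order $\log d$.
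\end{abstract}

\section{Introduction}
When samples are stored at different places, the accuracy with which their distribution can be learned depends on how many bits can be collected. We study the model
\[
X_1,\dots,X_n\overset{\text{i.i.d.}}{\sim}P_\theta,\qquad \theta\in\Theta\subset\bR^d,
\]
in which node $i$ holds $X_i$ and may send $k$ bits. As in Barnes, Han and \"Ozg\"ur \cite{bho}, there are three classes of protocols:
\begin{enumerate}
\item Independent protocols $\Ind$: a node's message depends only on its own sample;
\item Sequential protocols $\Seq$: the nodes speak in order, and each hears the earlier messages;
\item Blackboard protocols $\BB$: the nodes write public bits in an adaptive order, $k$ bits each.
\end{enumerate}
The parameter is estimated from the transcript $Y$, and the minimax risk over a class $\Pi$ is
\[
\calR_n(\Pi)=\inf_{\text{protocol in }\Pi}\ \inf_{\hat\theta}\ \sup_{\theta\in\Theta}\bE_\theta\|\hat\theta(Y)-\theta\|^2 .
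\]
The main theorem of \cite{bho} says that if $[-B,B]^d\subset\Theta$, then
\begin{equation}\label{eq:bho}
\calR_n(\BB)\ge \frac{d^2}{nF+d\pi^2/B^2}.
\end{equation}
Here $F=2^kI_0$ if all unit projections of the score have variance at most $I_0$, and $F=4k^{2/p}I_0$ if their squared $\Psi_p$ norms are at most $I_0$. We find the optimal form of this bound in three settings.
\begin{enumerate}
\item General regular models: with $I_w(\theta)$ the Fisher information of a mixture $w$ of $k$-bit quantizers, $n\calR_n$ converges to $\sup_\theta\inf_w\Tr\, I_w(\theta)^{-1}$ for $\Seq$ and $\BB$, and to $\inf_w\sup_\theta\Tr\, I_w(\theta)^{-1}$ for $\Ind$ (Theorem~\ref{thm:main}). The first limit is determined within a factor $36$ by the tails of the score, with no assumption on their shape (Theorem~\ref{thm:tail}).
\item Gaussian location: for $\calN(\theta,\sigma^2I_d)$ with $2^k\le d+1$, the interactive limit is $\sigma^2d^2(1-2^{-k})/a_{2^k}^2$, where $a_N$ is the expected maximum of $N$ independent standard normals (Theorem~\ref{thm:simplex} and Corollary~\ref{cor:loc}).
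\item Gaussian covariance: for diagonal covariances we find the order of the risk for all $n,k,d$, all ranges of variances and all three classes (Theorem~\ref{thm:cov}). For variances in $[1,2]$, $k\le d$ and $nk\ge d$, the risk has order $d^2/(nk)$ without interaction. With interaction it is smaller by a factor of order $\min\{k,\log(2d/k),nk/d\}$.
\end{enumerate}

Lower bounds of the correct order are known for many models \cite{braverman,how,acst,caiwei}. The Fisher information method has been extended to mutual information constraints \cite{bo} and to $L_q$ losses \cite{co}. For Gaussian covariance estimation, \cite{bho} gave a bound of order $\max\{d^2/(nk^2),d/n\}$ and left its optimality open. Chen and \"Ozg\"ur \cite{co} list it as the one example in their paper whose tightness is unknown. Sharper results concern special cases: Kipnis and Duchi \cite{kd} found the exact constant for scalar location from one bit, and Chen, Kairouz and \"Ozg\"ur \cite{cko} found pointwise rates for discrete distributions. The closest analogue of Theorem~\ref{thm:main}(b) is Steinberger's efficiency theory for local privacy \cite{stein}, which also uses a two-stage procedure. Interaction is known to help in sparse estimation \cite{role} and in adapting to an unknown variance \cite{caiwei2}.

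A second line of work concerns optimal Gaussian quantizers. Tarpey \cite{tarpey} conjectured that the best $d+1$ points for $\calN(0,I_d)$ form a regular simplex. Gou and Long \cite{gl} recently proved the three-point case with computer assistance, and showed that their method does not extend to four points. For points of equal norm the problem is the simplex mean width conjecture, proved by Mulgund \cite{mul1,mul2} and by Jin, Li, Tan and Wang \cite{jltw}. Our proof allows arbitrary norms and builds on ideas from \cite{mul2,jltw}, as explained in Appendix~\ref{app:simplex}.

\subsection{Organization of the Paper}
Section~\ref{sec:fisher} studies the Fisher information of one quantized sample. Section~\ref{sec:est} proves the main theorem and applies it to the Gaussian location model. Section~\ref{sec:cov} treats Gaussian covariance estimation at finite sample sizes. The remaining proofs are in the appendices.

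\section{Fisher information from a quantized sample}\label{sec:fisher}
Let $P_\theta$ have density $f(x|\theta)$ with respect to $\nu$, for $\theta$ in an open set containing $\Theta$. Throughout, the model is \emph{regular}: $\theta\mapsto\xi_\theta=\sqrt{f(\cdot|\theta)}$ is continuously differentiable as a map into $L^2(\nu)$. This is the usual joint form of the coordinatewise conditions in \cite{bho}. Since $\xi_\theta\ge0$, its derivative $\dot\xi_\theta$ vanishes almost everywhere on $\{\xi_\theta=0\}$. The score is $S_\theta=2\dot\xi_\theta/\xi_\theta$, and $I_X(\theta)=\bE_\theta[S_\theta S_\theta^T]$. The map $\theta\mapsto f(\cdot|\theta)$ is continuously differentiable into $L^1(\nu)$, with derivative $S_\theta f$.

Put $N=2^k$. A \emph{quantizer} $q$ is a family of measurable functions $b_1,\dots,b_N\ge0$ with sum one. It outputs $M=m$ with probability $b_m(X)$. With $p_m(\theta)=\bE_\theta b_m$ we have $\nabla p_m=\bE_\theta[b_mS_\theta]$, and the Fisher information of $M$ is
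\[
I_q(\theta)=\sum_{m:\,p_m>0}\frac{\nabla p_m\nabla p_m^T}{p_m}.
\]
A \emph{design} $w$ is a finitely supported probability distribution on quantizers, and $I_w=\sum_qw_qI_q$. For a square-integrable vector $S=S(X)$ define
\[
F_k(S)=\sup_q\bE\big\|\bE[S|M]\big\|^2 .
\]
Then $\sup_w\Tr(AI_w(\theta)A)=F_k(AS_\theta)$ for every symmetric matrix $A$.

We need two lemmas. The first is the classical link between quantization of the score and Fisher information; see, e.g., \cite{vts}.

\begin{lem}\label{lem:lloyd}
$F_k(S)=\sup_{t_1,\dots,t_N\in\bR^d}\bE\max_m\big(2\langle t_m,S\rangle-\|t_m\|^2\big)$.
\end{lem}
\begin{proof}
With $c_m=\bE[S|M=m]$,
\[
\sum_m\bE\big[b_m(2\langle t_m,S\rangle-\|t_m\|^2)\big]=\sum_mp_m\big(\|c_m\|^2-\|c_m-t_m\|^2\big).
\]
Maximize over the $t_m$ and over $q$, in the two possible orders.
\end{proof}

\begin{lem}\label{lem:cont}
On a compact set $K$ of parameters, the functions $I_w(\cdot)$, over all designs, are uniformly bounded and equicontinuous. If every $b_m$ is replaced by $(1-\eta)b_m+\eta/N$, the change in $I_w(\theta)$ tends to zero with $\eta$, uniformly in $w$ and $\theta\in K$.
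\end{lem}
\begin{proof}
The pairs $(p,z)=(\bE_\theta b,\bE_\theta[bS_\theta])$ with $\theta\in K$ and $0\le b\le1$ form a bounded set. They are equicontinuous in $\theta$, and the replacement moves them by $O(\eta)$. It therefore suffices to show that $zz^T/p$ is uniformly continuous on this set. This follows if $\|z\|^2/p\to0$ uniformly as $p\to0$.

By Cauchy--Schwarz, $\|z\|^2/p\le4\int b\|\dot\xi_\theta\|^2d\nu$. Suppose $\theta_j\to\theta$ and $\bE_{\theta_j}b_j\to0$. Then $\bE_\theta b_j\to0$, so $4\int b_j\|\dot\xi_\theta\|^2d\nu=\bE_\theta[b_j\|S_\theta\|^2]\to0$. By $L^2$ continuity, $\int b_j\|\dot\xi_{\theta_j}\|^2d\nu\to0$ as well. Compactness of $K$ completes the proof.
\end{proof}

\subsection{Two-Sided Bounds on the Fisher Information}
For $Z\ge0$ let $\|Z\|_*=\sup\bE[Zb]/\sqrt{\bE b}$, the supremum being over $0\le b\le1$ with $\bE b>0$. This is a weak $L^2$ norm, and $\|Z\|_*\le\|Z\|_{L^2}$. Define
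\[
T_k(S)=\inf_{R\ge0}\Big\{\|R\|_{L^2}+2^{k/2}\sup_{\|u\|=1}\big\|(\langle u,S\rangle-R)_+\big\|_*\Big\},
\]
where $R$ ranges over nonnegative functions of $X$.

\begin{thm}\label{thm:tail}
For every square-integrable $S$, in every dimension and for every $k\ge1$,
\[
\tfrac1{36}T_k(S)^2\le F_k(S)\le T_k(S)^2 .
\]
\end{thm}

The upper bounds of \cite{bho} correspond to three choices of $R$. The choice $R=\|S\|$ gives the data processing bound, and $R=0$ gives $2^kI_0$. A constant $R$ of order $\sqrt{I_0}\,k^{1/p}$ gives the $\Psi_p$ bound up to a universal factor. Theorem~\ref{thm:tail} shows that some choice of $R$ is always tight. It is proved in Appendix~\ref{app:tail}.

\subsection{Application to the Gaussian Location Model}
For a Gaussian score we can be exact. Recall that $a_N$ is the expected maximum of $N$ independent standard normals, and set
\[
\gamma_N=\frac{N}{N-1}\,a_N^2 .
\]

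\begin{thm}[Tarpey's conjecture]\label{thm:simplex}
Let $Z\sim\calN(0,I_d)$, and let $N\ge2$ be any integer. For all $t_1,\dots,t_N\in\bR^d$,
\[
\bE\min_m\|Z-t_m\|^2\ge d-\gamma_N .
\]
If $N\le d+1$, equality holds for the vertices of a centered regular simplex of circumradius $\sqrt{\gamma_N}$.
\end{thm}

The proof is in Appendix~\ref{app:simplex}. We do not address uniqueness of the optimizer. Together with Lemma~\ref{lem:lloyd}, the theorem gives the following.

\begin{cor}\label{cor:fisher}
If $X\sim\calN(\theta,\sigma^2I_d)$, then $F_k(S_\theta)\le\gamma_{2^k}/\sigma^2$, with equality when $2^k\le d+1$.
\end{cor}

The corresponding constants in \cite{bho} and \cite{bo} are $32k/3$ and $2k\ln2$. Both exceed $\gamma_{2^k}$; for example, $\gamma_2=2/\pi$ and $\gamma_4\approx1.413$.

\section{Distributed Parameter Estimation}\label{sec:est}
\subsection{Problem Formulation}
We use the protocols of \cite{bho}. An independent protocol assigns a quantizer to each node. In a sequential protocol, the quantizer of a node may depend on the earlier messages. A blackboard protocol is a binary tree in which each internal vertex $v$ belongs to one node. At $v$ that node, holding $x$, writes $1$ with probability $b_v(x)$ and $0$ otherwise. Every path from the root to a leaf contains exactly $k$ vertices of each node. Thus $\Ind\subset\Seq\subset\BB$.

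Write $P_\theta^Y$ for the law of the transcript, $I_Y$ for its Fisher information, $P_\theta^q$ for the output law of $q$, and $D$ for relative entropy in nats. The next lemma, proved in Appendix~\ref{app:bb}, reduces a protocol to a design.

\begin{lem}\label{lem:bb}
For each blackboard protocol and each $\theta$ there is a design $w$ such that $I_Y(\theta)=nI_w(\theta)$ and, for every $\theta'$ with $P_{\theta'}$ equivalent to $P_\theta$,
\[
D(P_\theta^Y\|P_{\theta'}^Y)=n\sum_qw_qD(P_\theta^q\|P_{\theta'}^q).
\]
For an independent protocol, $w$ can be chosen not to depend on $\theta$.
\end{lem}

\subsection{Main Results for Distributed Parameter Estimation}
Below, $A$ ranges over nonzero symmetric $d\times d$ matrices, and $\Tr J^{-1}=\infty$ if $J$ is singular.

\begin{thm}\label{thm:main}
(a) If $\Theta$ contains a cube $\mathcal C$ that is a translate of $[-B,B]^d$, then for all $n$, $k$ and $A$,
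\begin{equation}\label{eq:finite}
\calR_n(\BB)\ge\frac{(\Tr A)^2}{n\sup_{\theta\in\mathcal C}F_k(AS_\theta)+\pi^2\Tr(A^2)/B^2}.
\end{equation}
(b) Let $\Theta$ be compact and equal to the closure of its interior. Suppose that $\theta\mapsto P_\theta$ is injective on $\Theta$ and that $I_X(\theta)$ is nonsingular there. Then for every $k\ge1$ the following limits exist and are finite:
\begin{align}
\lim_{n\to\infty}n\calR_n(\BB)=\lim_{n\to\infty}n\calR_n(\Seq)
&=\sup_{\theta\in\Theta}\inf_w\Tr\,I_w(\theta)^{-1}
=\sup_{\theta\in\Theta}\sup_A\frac{(\Tr A)^2}{F_k(AS_\theta)},\label{eq:int}\\
\lim_{n\to\infty}n\calR_n(\Ind)&=\inf_w\sup_{\theta\in\Theta}\Tr\,I_w(\theta)^{-1}.\label{eq:ind}
\end{align}
The limit \eqref{eq:int} can be approached arbitrarily closely by protocols with two rounds.
\end{thm}

With $A=I_d$, part (a) implies both cases of \eqref{eq:bho}. Part (b) shows that (a), optimized over the cube and over $A$, has the exact leading constant. By Theorem~\ref{thm:tail}, replacing $F_k$ by $T_k^2$ in \eqref{eq:int} loses at most a factor $36$.

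\begin{proof}
\emph{Duality.} Fix $\theta$. For $J\succeq0$,
\[
\Tr J^{-1}=\sup_A\{2\Tr A-\Tr(AJA)\}.
\]
The expression in braces is concave in $A$ and linear in $J$. The closure of $\{I_w(\theta)\}_w$ is convex and compact. The minimax theorem therefore gives $\inf_w\Tr\,I_w(\theta)^{-1}=\sup_A\{2\Tr A-F_k(AS_\theta)\}$. Optimizing the scale of $A$ proves the last equality in \eqref{eq:int}. This is the usual duality of optimal design \cite{puk}.

\emph{Lower bounds.} Let $\mu$ be the prior with density $\prod_iB^{-1}\cos^2(\pi\theta_i/2B)$ on $[-B,B]^d$, translated to $\mathcal C$. Put $V=\nabla_\theta\ln(\mu(\theta)P_\theta^Y(Y))$. The transcript takes finitely many values, and integration by parts gives $\bE[(\hat\theta-\theta)V^T]=I_d$. Also $\bE[VV^T]=\int I_Y\,d\mu+\pi^2B^{-2}I_d$. Cauchy--Schwarz yields the matrix van Trees inequality \cite{gill},
\begin{equation}\label{eq:vt}
\int\bE_\theta\|\hat\theta-\theta\|^2d\mu\ge\Tr\Big(\int I_Y\,d\mu+\frac{\pi^2}{B^2}I_d\Big)^{-1}.
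\end{equation}
Now $\Tr J^{-1}\ge(\Tr A)^2/\Tr(AJA)$, and Lemma~\ref{lem:bb} gives $\Tr(AI_Y(\theta)A)\le nF_k(AS_\theta)$. This proves (a).

For (b), center the cube at an interior point $\theta_0$ and take $B=n^{-1/4}$. By Lemma~\ref{lem:cont}, $F_k(AS_\theta)$ is continuous in $\theta$. Hence $\liminf n\calR_n(\BB)\ge(\Tr A)^2/F_k(AS_{\theta_0})$, and by continuity this extends to all $\theta_0\in\Theta$.

For independent protocols, suppose that $\rho=\liminf n\calR_n(\Ind)$ is finite. Along a subsequence attaining $\rho$, take schemes whose risks are within $n^{-2}$ of optimal, and let $w_n$ be their designs. By Lemma~\ref{lem:cont} and the Arzel\`a--Ascoli theorem, we may assume that $I_{w_n}\to J$ uniformly on $\Theta$. Applying \eqref{eq:vt} to the same shrinking cubes gives $\Tr J(\theta_0)^{-1}\le\rho$ at interior points, and hence on all of $\Theta$. In particular $J\succeq I_d/\rho$. It follows that $\limsup_n\sup_\theta\Tr\,I_{w_n}(\theta)^{-1}\le\rho$, which is the lower bound in \eqref{eq:ind}.

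\emph{First round.} We claim that there are finitely many events $E_l$ for which $\Psi(\theta)=(P_\theta(E_l))_l$ satisfies
\begin{equation}\label{eq:embed}
\|\Psi(\theta)-\Psi(\theta')\|\ge c\|\theta-\theta'\|,\qquad\theta,\theta'\in\Theta,
\end{equation}
with $c>0$. Since $I_X(\theta)$ is nonsingular, the gradients $\nabla P_\theta(E)$ span $\bR^d$. So $d$ events give such an inequality on a ball around $\theta$. Finitely many of these balls cover $\Theta$, which handles all pairs closer than some $\ell>0$. The pairs at distance at least $\ell$ form a compact set. By injectivity, each has a neighborhood that is separated by one event, and a finite subcover proves \eqref{eq:embed}. The design that is uniform on the indicators of the $E_l$ has nonsingular information on all of $\Theta$. Thus the right sides of \eqref{eq:int} and \eqref{eq:ind} are finite.

Fix $\varepsilon\in(0,1)$ and divide $\lceil\varepsilon n\rceil$ nodes evenly among these events. Let $\hat\Psi$ be the vector of empirical frequencies, and let $\tilde\theta\in\Theta$ minimize $\|\Psi(\cdot)-\hat\Psi\|$. By \eqref{eq:embed}, $\|\tilde\theta-\theta\|\le2\|\hat\Psi-\Psi(\theta)\|/c$. Hence $\bE_\theta\|\tilde\theta-\theta\|^4=O(n^{-2})$ uniformly in $\theta$.

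\emph{Second round.} Let $\rho$ exceed the right side of \eqref{eq:int}. By compactness and Lemma~\ref{lem:cont}, there is a finite family of designs such that, at every $\vartheta\in\Theta$, some member satisfies $\Tr\,I_w(\vartheta)^{-1}<\rho$. By the same lemma, we may assume that all weights are rational and all $b_m$ are bounded away from zero.

Choose a member $w$ that works at $\tilde\theta$. Assign quantizers $q_j$, in the proportions $w$, to $n'=(1-\varepsilon)n-O(1)$ fresh nodes. With $p_{q,m}=\bE_\theta b_m$ the output probabilities of $q$, put
\[
\hat\theta=\tilde\theta+I_w(\tilde\theta)^{-1}\frac1{n'}\sum_j\nabla\ln p_{q_j,M_j}(\tilde\theta).
\]
Given $\tilde\theta$, the average in this formula has mean
\[
\sum_qw_q\sum_m\frac{\nabla p_{q,m}(\tilde\theta)}{p_{q,m}(\tilde\theta)}\big(p_{q,m}(\theta)-p_{q,m}(\tilde\theta)\big)
=I_w(\tilde\theta)(\theta-\tilde\theta)+o(\|\theta-\tilde\theta\|).
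\]
Its covariance is at most $(I_w(\tilde\theta)+O(\|\theta-\tilde\theta\|))/n'$. The error terms are uniform, because only finitely many positive $C^1$ functions occur. The fourth moment bound shows that the squared conditional bias of $\hat\theta$ has expectation $o(1/n)$. Therefore $\sup_\theta\bE_\theta\|\hat\theta-\theta\|^2\le(\rho+o(1))/n'$. Letting $\varepsilon\to0$ proves \eqref{eq:int}.

If $\rho$ exceeds the right side of \eqref{eq:ind}, a single design works at every $\vartheta$. The nodes then do not need to know $\tilde\theta$, so the same scheme is an independent protocol.
\end{proof}

\subsection{Application to the Gaussian Location Model}
\begin{cor}\label{cor:loc}
Let $X\sim\calN(\theta,\sigma^2I_d)$ and $\Theta=[-B,B]^d$. For all $n,k,d$,
\[
\calR_n(\BB)\ge\frac{d^2}{n\gamma_{2^k}/\sigma^2+d\pi^2/B^2}.
\]
If $2^k\le d+1$, then $n\calR_n(\BB)$ and $n\calR_n(\Seq)$ converge to $\sigma^2d^2/\gamma_{2^k}$.
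\end{cor}
\begin{proof}
The inequality is \eqref{eq:finite} with $A=I_d$, combined with Corollary~\ref{cor:fisher}. For the limit, fix $\theta$ and take a quantizer $q$ with $\Tr\,I_q(\theta)=\gamma_{2^k}/\sigma^2$. Average it over all signed permutations of the coordinates of $X-\theta$. The resulting design has information $\gamma_{2^k}I_d/(d\sigma^2)$ at $\theta$. Now apply \eqref{eq:int}.
\end{proof}

For $d=k=1$ this is the constant $\pi\sigma^2/2$ of \cite{kd}. For $2^k>d+1$ the same argument gives the limit $\sigma^2d^2/F_k(Z)$ with $Z\sim\calN(0,I_d)$, but we have no closed form for it.

\section{Distributed Estimation of Gaussian Covariances}\label{sec:cov}
Theorem~\ref{thm:main}(b) keeps $d$ and $k$ fixed. We now let all parameters vary, in the model left open in \cite{bho}. Let $X\sim\calN(0,\mathrm{diag}(\theta))$ and $\Theta=[\sigma_{\min}^2,\sigma_{\max}^2]^d$, with $0<\sigma_{\min}<\sigma_{\max}$. Put
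\[
\delta=1-\frac{\sigma_{\min}^2}{\sigma_{\max}^2},\qquad\kappa=\min\{k,d\},\qquad
\beta=\frac{n\kappa}{d},\qquad L=\min\Big\{\kappa,\log_2\frac{2d}{\kappa}\Big\}.
\]
In this section $c$, $C$ and the constants in $\asymp$ are positive and universal.

\begin{thm}\label{thm:cov}
For all $n,k,d\ge1$,
\begin{align*}
\calR_n(\BB)\asymp\calR_n(\Seq)&\asymp\sigma_{\max}^4\,d\,\min\Big\{\delta^2,\frac1{\beta\min\{L,\beta\}}\Big\},\\
\calR_n(\Ind)&\asymp\sigma_{\max}^4\,d\,\min\Big\{\delta^2,\frac1{\beta\min\{L,1/\delta\}}\Big\}.
\end{align*}
\end{thm}

Take $\delta=1/2$ and $n\ge d$. The bound of \cite{bho} is then attained for $k\le\log_2d$, but for growing $k$ only with interaction. At $k=\sqrt d$ it is too small by a factor of order $\sqrt d/\log d$, even for blackboard protocols. The theorem also shows that Theorem~\ref{thm:main}(b) has no general finite-sample version with universal constants. When $1\le\beta\le L$, the interactive risk exceeds $1/n$ times the limit \eqref{eq:int} by a factor of order $L/\beta$.

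The lower bound uses Assouad's method, as in \cite{acst}. The schemes report the positions of unusually large observations. This idea was used for correlation estimation by Hadar and Shayevitz \cite{hs}.

\begin{proof}
Scale so that $\sigma_{\max}=1$.

\emph{Lower bounds.} Fix $0<\varepsilon\le\delta/2$, and put $l=(1+\delta/2)^{-1}$ and $l'=l/(1+\varepsilon)$. Then $l'\ge1-\delta$, $l\ge2/3$ and $l-l'\ge\varepsilon/3$. Draw $\theta$ uniformly from $\{l',l,1\}^d$. When $\theta_i=l$, let $\theta^i$ be $\theta$ with this coordinate changed to $l'$. Set
\[
\mathcal D=\bE\sum_{i:\theta_i=l}D(P_\theta^Y\|P_{\theta^i}^Y).
\]
Under $\theta$ and $\theta^i$, the two mean squared errors in coordinate $i$ sum to at least $\frac12(l-l')^2(1-\mathrm{TV}(P_\theta^Y,P_{\theta^i}^Y))$. By the inequalities of Pinsker and Jensen, the Bayes risk is at least $c\varepsilon^2d$ whenever $\mathcal D\le d/3$.

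For a quantizer $q$, let $D_q(\theta)=\sum_{i:\theta_i=l}D(P_\theta^q\|P_{\theta^i}^q)$. We claim that
\begin{equation}\label{eq:claim}
\max_\theta D_q(\theta)\le C\kappa\min\{\varepsilon,\varepsilon^2L\},\qquad
\bE D_q(\theta)\le C\kappa\varepsilon^2/\delta .
\end{equation}
By Lemma~\ref{lem:bb}, this gives $\mathcal D\le Cd\beta\min\{\varepsilon,\varepsilon^2L\}$ for blackboard protocols. For independent protocols the design does not depend on $\theta$, so also $\mathcal D\le Cd\beta\varepsilon^2/\delta$. Both lower bounds follow by taking $\varepsilon^2$ to be a small multiple of the corresponding minimum in the theorem.

If $k>d$, then \eqref{eq:claim} follows from the data processing bound $D_q\le Cd\varepsilon^2$. So let $k\le d$. Fix $\theta$ and put $Z_i=X_i/\sqrt{\theta_i}$. For a message $m$ of probability $p_m>0$, let $Q_i$ be the conditional law of $Z_i$ given $m$, and set
\[
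K_i=D(Q_i\|\calN(0,1)),\qquad y_i=\bE[Z_i^2|m].
\]
Since the $Z_i$ are independent, $\sum_iK_i\le\ln(1/p_m)$. Also $\bP(\ln(1/p_M)>k\ln2+t)\le e^{-t}$. Averaging over the message gives
\begin{equation}\label{eq:K}
\bE_\theta\sum_iK_i\le Ck,\qquad\bE_\theta\Big(\sum_iK_i\Big)^2\le Ck^2 .
\end{equation}
The maximum entropy property of the Gaussian gives
\begin{equation}\label{eq:maxent}
K_i\ge\tfrac12(y_i-1-\ln y_i),\qquad\text{and so}\qquad y_i\le C(1+K_i).
\end{equation}

Suppose $\theta_i=l$. The probability of $m$ under $\theta^i$ is $r_ip_m$, where $r_i=\bE_{Q_i}\Lambda$ and $\Lambda(z)=\sqrt{1+\varepsilon}\,e^{-\varepsilon z^2/2}$. Thus $D(P_\theta^q\|P_{\theta^i}^q)=\bE_\theta\chi(r_i)$, with $\chi(r)=r-1-\ln r$. We show that
\begin{equation}\label{eq:chi}
\chi(r_i)\le C\min\{\varepsilon K_i,\ \varepsilon^2K_i(1+y_i),\ \varepsilon^2(1+y_i)^2\}.
\end{equation}
By Jensen's inequality, $-\varepsilon y_i/2\le\ln r_i\le\varepsilon/2$. For $r\le2$ we have $\chi(r)\le C\min\{|\ln r|,\ln^2r\}$. If $K_i>1$, then $1+y_i\le CK_i$, and \eqref{eq:chi} follows.

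Suppose instead that $K_i\le1$. The function $\psi=(1-\Lambda)/\varepsilon$ has Gaussian mean zero and satisfies $|\psi(z)|\le(1+z^2)/2$. Hence $\ln\bE e^{\lambda\psi(Z_i)}\le C\lambda^2$ for $|\lambda|\le1/2$. The Donsker--Varadhan inequality with $\lambda=\pm\sqrt{K_i}/2$ gives $|r_i-1|\le C\varepsilon\sqrt{K_i}$. Moreover $r_i\ge c$, because $y_i\le C$. So $\chi(r_i)\le C\varepsilon^2K_i$, which again gives \eqref{eq:chi}.

Combining \eqref{eq:K}--\eqref{eq:chi} gives $D_q\le C\varepsilon k$ and $D_q\le C\varepsilon^2k^2$. For every $\tau\ge1$, \eqref{eq:chi} also gives
\begin{equation}\label{eq:split}
\chi(r_i)\le C\varepsilon^2\big(\tau K_i+y_i^2\,1\{y_i>2\tau\}\big).
\end{equation}
By Jensen's inequality, $\bE_\theta[y_i^21\{y_i>2\tau\}]\le4\bE(Z_i^2-\tau)_+^2\le Ce^{-\tau/4}$. Taking $\tau=4\ln(2d/k)$ yields $D_q\le C\varepsilon^2k\ln(2d/k)$. This proves the first part of \eqref{eq:claim}.

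For the second part, use a superscript $+$ for quantities computed after changing $\theta_i$ from $l$ to $1$. The likelihood ratio of this change is $\Lambda^+(Z_i)$, where $\Lambda^+(z)=\sqrt l\,e^{(1-l)z^2/2}\ge c\delta z^2$. Hence $p_m^+\ge c\delta p_my_i$. Since $\Lambda^+$ increases with $z^2$,
\[
y_i^+=l\,\frac{\bE_{Q_i}[Z_i^2\Lambda^+]}{\bE_{Q_i}\Lambda^+}\ge ly_i\ge\tfrac23y_i .
\]
If $y_i>6$, then \eqref{eq:maxent} gives $K_i^+\ge cy_i$, and so $p_my_i^2\le Cp_m^+K_i^+/\delta$. Now \eqref{eq:split} with $\tau=3$ shows that
\[
D(P_\theta^q\|P_{\theta^i}^q)\le C\varepsilon^2\big(\bE_\theta K_i+\delta^{-1}\bE_{\theta^+}K_i^+\big).
\]
The parameters $\theta$ and $\theta^+$ have the same prior probability. Averaging over the prior, summing over $i$ and using \eqref{eq:K} completes the proof of \eqref{eq:claim}.

\emph{Upper bounds.} A constant estimator has risk at most $d\delta^2$. For the other bounds, each node adds independent standard normal noise to its coordinates. Their variances become $v_i=1+\theta_i\in[1,2]$.

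Fix an integer $1\le\tau\le L$ and an interval $J\subset[1,2]$ of length at most $1/\tau$. Choose $t$ so that $g(v)=\bP(vZ^2>t)$ equals $2^{-\tau-1}$ at $v=\max J$, where $Z$ is standard normal. On $J$, the number $z=\sqrt{t/v}$ satisfies $z\ge1$ and $z^2\asymp\tau$. The Mills ratio bounds give $(\ln g)'\asymp z^2$. Therefore
\begin{equation}\label{eq:g}
(\ln g)'\asymp\tau\quad\text{and}\quad g\asymp2^{-\tau}\qquad\text{on }J .
\end{equation}
Each coordinate is given such an interval and threshold. We say that it \emph{fires} at a node if its square exceeds its threshold.

Split the coordinates into $\lceil d/(2^\tau-1)\rceil$ blocks of size at most $2^\tau-1$. A \emph{report} on a block names its first active coordinate that fires, or is $0$ if there is none. A report takes $\tau$ bits, so one node can report on $\lfloor\kappa/\tau\rfloor$ blocks. Since $2^\tau\le2d/\kappa$, collecting $r2^\tau$ reports on every block, from distinct nodes within each block, uses at most $Cr\tau d/\kappa$ nodes.

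\emph{The independent scheme.} Take $\tau=\lfloor\min\{L,1/\delta\}\rfloor$, $J=[2-\delta,2]$ and $r=\lfloor c\beta/\tau\rfloor$, with $c$ small enough that $n$ nodes suffice. All coordinates are active. If $r=0$, then $1/(\beta\tau)\ge c\delta^2$, and the constant estimator is enough.

Otherwise, let $s_i\ge1/2$ be the probability that no earlier coordinate in the block of $i$ fires. A report equals $i$ with probability $e_i=s_ig(v_i)$. Both events can be read from the reports; let $\hat s_i$ and $\hat e_i$ be their frequencies. Then $\hat g_i=\hat e_i/\max\{\hat s_i,1/2\}$ satisfies
\[
|\hat g_i-g(v_i)|\le2|\hat e_i-e_i|+2g(v_i)|\hat s_i-s_i|.
\]
Its mean squared error is thus at most $C4^{-\tau}/r$. Let $\hat v_i$ be the point of $J$ where $g$ is closest to $\hat g_i$. By \eqref{eq:g}, $\bE(\hat v_i-v_i)^2\le C/(r\tau^2)\le C/(\beta\tau)$, as required.

\emph{The sequential scheme.} We first describe one stage, with parameters $\tau,r$ and publicly known intervals $J_i$. All coordinates start active, and a coordinate becomes inactive once it has been reported $r$ times. A report \emph{examines} $i$ if $i$ is active and no earlier active coordinate of its block fires. This depends only on earlier nodes and on other coordinates. So the outcomes of the examinations of $i$ are an initial segment of an i.i.d.\ Bernoulli sequence with parameter $g_i(v_i)$. They can be read from the reports. Let $T_i$ be the index of the $r$th success in this sequence.

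Choose an integer $C_1$ with $1/g_i\le C_12^\tau$ on $J_i$, and collect $(C_1+1)r2^\tau$ reports per block. At most $r2^\tau$ of them are nonzero, and a zero report examines every active coordinate. The transcript therefore determines $\min\{T_i,C_1r2^\tau\}$. This is enough to compute the point $\hat v_i\in J_i$ where $1/g_i$ is closest to $T_i/r$.

If $v_i\in J_i$, then \eqref{eq:g} gives $|\hat v_i-v_i|\le C\tau^{-1}|g_i(v_i)T_i/r-1|$. Here $g_i(v_i)T_i$ is a sum of $r$ independent variables with mean one and universally bounded sixth moments. Hence
\begin{equation}\label{eq:stage}
\bE|\hat v_i-v_i|^6\le C\tau^{-6}r^{-3}.
\end{equation}
This holds whether or not the intervals of the other coordinates contain their variances.

Let $c$ be small. If $c\beta<1$, the constant estimator is enough. Otherwise let $2^S$ be the largest power of two not exceeding $\min\{L,c\beta\}$, and put $r=\lfloor c\beta/2^S\rfloor$. Run stages $s=0,\dots,S$ on fresh nodes, with
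\[
\tau_s=2^s,\qquad r_s=\lceil r2^{3(S-s)/4}\rceil .
\]
Together they use at most $C(d/\kappa)\sum_sr_s2^s\le C(d/\kappa)r2^S\le n$ nodes. Start with $J_i=[1,2]$. After stage $s$, replace $J_i$ by a subinterval of length $2^{-s-1}$ that contains every point of $J_i$ within $2^{-s-2}$ of $\hat v_i$.

By \eqref{eq:stage} and Markov's inequality, $v_i$ is first excluded after stage $s$ with probability at most $Cr_s^{-3}$. In that case the final error is at most $2^{-s}$. The estimate from the last stage therefore satisfies
\[
\bE(\hat v_i-v_i)^2\le\frac{C4^{-S}}r+C\sum_{s<S}4^{-s}r_s^{-3}\le\frac{C4^{-S}}{r}\le\frac C{\beta\min\{L,\beta\}}.
\]
Summing over $i$ completes the proof.
\end{proof}

\appendices
\section{Proof of Theorem~\ref{thm:tail}}\label{app:tail}
Fix $R$ and let $\Lambda=\sup_{\|u\|=1}\|(\langle u,S\rangle-R)_+\|_*$. Let $u_m$ be a unit vector in the direction of $c_m=\bE[S|m]$. Then
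\[
\|c_m\|=\bE[\langle u_m,S\rangle|m]\le\bE[R|m]+\Lambda/\sqrt{p_m}.
\]
The inequalities of Minkowski and Jensen give $(\sum_mp_m\|c_m\|^2)^{1/2}\le\|R\|_{L^2}+\sqrt N\Lambda$. This is the upper bound.

For the lower bound we use a greedy argument, as in submodular maximization \cite{nwf}. Write $F=F_k(S)$ and $\lambda=F/(N-1)$. For a finite set $\mathcal T\subset\bR^d$ containing $0$, let $h_{\mathcal T}=\max_{t\in\mathcal T}(2\langle t,S\rangle-\|t\|^2)\ge0$. By Lemma~\ref{lem:lloyd}, $\bE h_{\mathcal T}\le F$ whenever $|\mathcal T|\le N$. Starting from $\{0\}$, we therefore cannot add $N-1$ points that each increase $\bE h_{\mathcal T}$ by more than $\lambda$. So some $h=h_{\mathcal T}$ satisfies
\begin{equation}\label{eq:greedy}
\bE h\le F,\qquad\bE\big(2\langle t,S\rangle-\|t\|^2-h\big)_+\le\lambda\quad\text{for all }t\in\bR^d .
\end{equation}
Take $R=2\sqrt h$, so that $\|R\|_{L^2}\le2\sqrt F$. Fix a unit vector $u$ and $s>0$, and put $Z=\langle u,S\rangle$. On the event $\{s\le Z<2s,\ Z>R\}$,
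\[
2sZ-s^2-h\ge2sZ-s^2-Z^2/4\ge3s^2/4 .
\]
By \eqref{eq:greedy} with $t=su$, this event has probability at most $4\lambda/(3s^2)$. Summing over $s,2s,4s,\dots$ gives $\bP(Z\ge s,\,Z>R)\le16\lambda/(9s^2)$. Hence, for $0\le b\le1$,
\[
\bE[(Z-R)_+b]\le\int_0^\infty\min\Big\{\bE b,\frac{16\lambda}{9s^2}\Big\}ds=\frac83\sqrt{\lambda\,\bE b}.
\]
Since $N\lambda\le2F$, we conclude that $T_k(S)\le(2+8\sqrt2/3)\sqrt F\le6\sqrt F$. \qed

\section{Proof of Theorem~\ref{thm:simplex}}\label{app:simplex}
At an extremal covariance, the first-order conditions make a certain matrix positive semidefinite, as in \cite{mul2}. We prove the reverse inequality for its $2\times2$ minors by interpolating between a cell and the reflection of its neighbor. This strategy is due to Jin, Li, Tan and Wang \cite{jltw}, who used it for congruent spherical caps. The change of variables in Step 4 is of the kind used by Ball \cite{ball}. The additional ingredient here is the function \eqref{eq:G}, for which the terms caused by unequal norms cancel.

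For an $N\times N$ matrix $\Sigma\succeq0$, let $U$ be Gaussian with covariance $\Sigma$ and means $\bE U_i=-\Sigma_{ii}/2$. Put $\mathcal F(\Sigma)=\bE\max_iU_i$. If $\Sigma$ is the Gram matrix of $t_1,\dots,t_N$, then
\[
\bE\min_i\|Z-t_i\|^2=d-2\mathcal F(\Sigma).
\]
We must show that $\mathcal F\le\gamma_N/2$. By continuity, it suffices to do so on the set $\{\Sigma\succeq\varepsilon I\}$ for each $\varepsilon>0$.

\emph{Step 1: a maximizer exists.} Take a maximizing sequence. After passing to a subsequence, the principal submatrix on some index set $\mathcal I$ converges, and the variances outside $\mathcal I$ tend to infinity. For $i\notin\mathcal I$ and fixed $M$, we have $\bE(U_i+M)_+\to0$. Also
\[
\max_iU_i\le\max\Big\{-M,\max_{i\in\mathcal I}U_i\Big\}+\sum_{i\notin\mathcal I}(U_i+M)_+ .
\]
Letting $M\to\infty$ shows that $\mathcal I\ne\emptyset$, and that the supremum is at most the value of $\mathcal F$ at the limiting submatrix. If $|\mathcal I|<N$, adjoining independent coordinates of variance $\varepsilon$ increases this value strictly, which is impossible. So a maximizer exists. Denote it by $\Sigma$.

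\emph{Step 2: first-order conditions.} Let $E_i$ be the event that $U_i$ is the largest coordinate, and let $p_i=\bP(E_i)$. As a function of the mean vector, $\bE\max_iU_i$ is smooth, with gradient $p$. Its Hessian $H$ satisfies $H\one=0$. By the heat equation, the derivative with respect to the covariance at fixed mean is $H/2$. Thus
\[
d\mathcal F=-\tfrac12\Tr(W\,d\Sigma),\qquad W=\mathrm{diag}(p)-H .
\]
All positive semidefinite directions are feasible, and so are the directions $\pm(\Sigma-\varepsilon I)$. Therefore $W\succeq0$ and $\Tr(W(\Sigma-\varepsilon I))=0$. Since both factors are positive semidefinite,
\begin{equation}\label{eq:kkt}
W\succeq0,\qquad W\Sigma=\varepsilon W .
\end{equation}

\emph{Step 3: a log-concave function of two variables.} Let $\Delta=U_1-U_2$. It has mean $\mu=(\Sigma_{22}-\Sigma_{11})/2$ and variance $s^2\ge2\varepsilon$. Let $\phi$ be its density. For $i\ge3$, write
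\[
U_i-U_1=V_i-\alpha_i\Delta,\qquad\text{so that}\qquad U_i-U_2=V_i+(1-\alpha_i)\Delta,
\]
where $V=(V_i)_{i\ge3}$ is a nondegenerate Gaussian vector independent of $\Delta$. Its distribution function $g(z)=\bP(V\le z)$ is positive and real analytic. It is log-concave by Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{prekopa}. If $N=2$, take $g=1$. Define
\begin{equation}\label{eq:G}
G(x,y)=\phi(0)\,g\big(x\alpha+y(\one-\alpha)\big)\exp\Big(-\frac{(x+y)^2}{2s^2}+\frac{\mu(x-y)}{s^2}\Big).
\end{equation}
This function is positive, smooth and log-concave. For $x,y>0$,
\[
G(x,0)=\phi(x)\bP(E_1|\Delta=x),\qquad G(0,y)=\phi(-y)\bP(E_2|\Delta=-y).
\]
Differentiating $p_1=\int_0^\infty\phi(x)g(x\alpha)dx$ with respect to the means of $U_2$ and of $U_i$, $i\ge3$, gives
\[
\omega:=W_{12}=G(0,0)>0,\qquad W_{1i}=\int_0^\infty\phi(x)\,(\partial_ig)(x\alpha)\,dx .
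\]
Since $H\one=0$, we have $\sum_{i\ge3}W_{1i}=p_1-W_{11}-\omega$. Consequently
\begin{equation}\label{eq:flux}
\int_0^\infty(\partial_xG+\partial_yG)(x,0)\,dx=p_1-W_{11}-\omega-\frac2{s^2}\bE[\Delta1_{E_1}].
\end{equation}
Put $e=(1,-1,0,\dots,0)^T$. Gaussian integration by parts, together with \eqref{eq:kkt} and $\Sigma_{11}-\Sigma_{12}=s^2/2-\mu$, gives
\[
\bE[\Delta1_{E_1}]=\mu p_1+(H\Sigma e)_1
=\mu p_1+p_1(\Sigma_{11}-\Sigma_{12})-\varepsilon(We)_1
=\frac{s^2p_1}2-\varepsilon(W_{11}-\omega).
\]
Insert this in \eqref{eq:flux} and use $\int_0^\infty\partial_xG(x,0)dx=-\omega$. With $\lambda=2\varepsilon/s^2\in(0,1]$, we obtain
\[
A_1:=-\int_0^\infty\partial_yG(x,0)\,dx=(1-\lambda)W_{11}+\lambda\omega .
\]
Exchanging the indices $1$ and $2$ exchanges the arguments of $G$. So also
\[
A_2:=-\int_0^\infty\partial_xG(0,y)\,dy=(1-\lambda)W_{22}+\lambda\omega .
\]
Since $W\succeq0$, we have $W_{11}W_{22}\ge\omega^2$ and $W_{11}+W_{22}\ge2\omega$. Hence
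\begin{equation}\label{eq:psd}
A_1,A_2>0,\qquad A_1A_2\ge\omega^2 .
\end{equation}

\emph{Step 4: the reverse inequality.} Write $u(x)=G(x,0)$ and $v(y)=G(0,y)$. Define an increasing diffeomorphism $y=y(x)$ of $(0,\infty)$ by
\[
\int_x^\infty u(r)\frac{dr}r=\int_y^\infty v(r)\frac{dr}r .
\]
Near zero, the left side equals $-\omega\ln x+\text{const}+o(1)$, and similarly for the right side. So $x/y\to\zeta\in(0,\infty)$ as $x\downarrow0$. Differentiating gives $\varrho:=xy'/y=u(x)/v(y)$. By concavity of $\ln G$, its tangent plane at $(x,0)$ lies above it at $(0,y)$. The gap is
\[
\Gamma(x)=\ln\varrho+\frac{-xu'(x)+y\,\partial_yG(x,0)}{u(x)}\ge0 .
\]
Using $(xu/y)'=xu'/y+(1-\varrho)u/y$, we can rewrite this as
\[
-\partial_yG(x,0)=-\Big(\frac{xu}y\Big)'-\frac uy\big(\varrho-1-\ln\varrho+\Gamma\big).
\]
The function $xu/y$ tends to $\zeta\omega$ at zero and to $0$ at infinity. Therefore
\begin{equation}\label{eq:rev}
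A_1=\zeta\omega-\int_0^\infty\frac uy\big(\varrho-1-\ln\varrho+\Gamma\big)dx\le\zeta\omega .
\end{equation}
The same argument with the inverse map gives $A_2\le\omega/\zeta$. By \eqref{eq:psd}, equality holds in \eqref{eq:rev}. Thus $\varrho\equiv1$ and $\Gamma\equiv0$.

\emph{Step 5: symmetry.} Since $\Gamma\equiv0$, the function $\ln G$ is affine on the segment from $(x,0)$ to $(0,y(x))$. In \eqref{eq:G}, the term $-(x+y)^2/(2s^2)$ is strictly concave along this segment unless $y(x)=x$, and the other terms of $\ln G$ are concave. So $y(x)=x$. Since $\varrho=1$, the values at the two endpoints agree, and $G$ is constant on the segment. That is,
\[
g\big(\tfrac r2\one+t(\alpha-\tfrac12\one)\big)\,e^{\mu t/s^2}=g\big(\tfrac r2\one\big)\qquad\text{for }|t|\le r .
\]
Letting $r\to\infty$ with $t$ fixed gives $\mu=0$. For fixed $r>0$, analyticity then extends the identity to all real $t$. If some $\alpha_i\ne1/2$, the left side tends to zero as $t(\alpha_i-1/2)\to-\infty$, a contradiction. Hence $\alpha_i=1/2$ for all $i\ge3$.

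Now $\mu=0$ means $\Sigma_{11}=\Sigma_{22}$. Since $\alpha_is^2=\mathrm{Cov}(U_1-U_i,\Delta)$, the equality $\alpha_i=1/2$ then means $\Sigma_{i1}=\Sigma_{i2}$. The pair $1,2$ was arbitrary, so $\Sigma=\sigma^2I+\eta\one\one^T$ for some $\sigma>0$ and $\eta\ge-\sigma^2/N$. The differences of the $U_i$ have the same law as those of $N$ independent $\calN(0,\sigma^2)$ variables. Thus
\[
\mathcal F(\Sigma)=\sigma a_N-\frac{\sigma^2+\eta}2\le\sigma a_N-\frac{N-1}{2N}\sigma^2\le\frac{\gamma_N}2 .
\]
This proves the inequality. The same formula gives $\mathcal F=\gamma_N/2$ at $\sigma=Na_N/(N-1)$ and $\eta=-\sigma^2/N$. These values describe the Gram matrix of a centered regular simplex of circumradius $\sqrt{\gamma_N}$, which fits in $\bR^d$ when $N\le d+1$. \qed

\section{Proof of Lemma~\ref{lem:bb}}\label{app:bb}
We start from the product form of the transcript distribution, used in \cite{braverman,how,bho}. For a leaf $y$, let $b_{j,y}(x)$ be the product of the probabilities of the bits that node $j$, holding $x$, writes along the path to $y$. Put $\bar b_{j,y}(\theta)=\bE_\theta b_{j,y}$. Then $P_\theta^Y(y)=\prod_j\bar b_{j,y}(\theta)$.

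Fix $j$. Draw the samples of the other nodes from $P_\theta$. At every vertex belonging to another node, draw in advance the bit that would be written there, and delete the other branch. The remaining tree branches only at vertices of node $j$, exactly $k$ times on each path. It therefore has $2^k$ leaves, and the functions $b_{j,y}$ at these leaves form a quantizer. Only finitely many quantizers arise in this way. A leaf $y$ survives with probability $\prod_{i\ne j}\bar b_{i,y}(\theta)$.

Let $w$ be the law of this quantizer when $j$ is also drawn uniformly. For every functional $\Psi$,
\begin{equation}\label{eq:prune}
\sum_j\sum_y\Psi(b_{j,y})\prod_{i\ne j}\bar b_{i,y}(\theta)=n\sum_qw_q\sum_m\Psi(b_m^q),
\end{equation}
where $b_m^q$ are the functions defining $q$. The choice $\Psi(b)=\bE_\theta b\,\ln(\bE_\theta b/\bE_{\theta'}b)$ gives the identity for relative entropy.

The score of $Y$ is $\sum_j\nabla\ln\bar b_{j,Y}$. For $i\ne j$, the cross term in its covariance is
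\[
\bE_\theta\Big[S_\theta(X_i)S_\theta(X_j)^T\sum_y\prod_lb_{l,y}(X_l)\Big]=\bE_\theta[S_\theta(X_i)S_\theta(X_j)^T]=0 .
\]
The diagonal terms add up to \eqref{eq:prune} with $\Psi(b)=\bE_\theta[bS_\theta]\bE_\theta[bS_\theta]^T/\bE_\theta b$. In both choices we set $\Psi(b)=0$ when $\bE_\theta b=0$. Hence $I_Y(\theta)=nI_w(\theta)$. For an independent protocol, both identities hold with $w$ the empirical distribution of the $n$ quantizers. \qed

\end{document}
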